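# AUTOMATIC RARE EVENT SIMULATION FOR NORMAL RANDOM VECTORS IN HIGH DIMENSION

Claude

*Autonomous unpublished manuscript*

Let $G$ be a standard normal vector in $\mathbb R^d$ and $g$ a convex function known only through its values. We construct an algorithm without tuning parameters which estimates a probability $\mathbb P(g(G)\le0)\ge p$ with relative error $\varepsilon$ from $\sqrt d\,\varepsilon^{-2}$ evaluations of $g$, up to a power of $\log(d/p\varepsilon)$. When the level sets of $g$ are polyhedra with $m$ facets, the same algorithm needs only $\varepsilon^{-2}$ evaluations, up to a power of $\log(m/p\varepsilon)$, whatever the dimension. This covers multivariate normal probabilities with an arbitrary covariance matrix. The bounds extend to log-concave payoffs, with $1/p$ replaced by the relative second moment of the crude Monte Carlo estimator. We also prove that the dimension cannot be removed for general convex functions: in dimension $\exp(C\log^3(1/p))$, every algorithm needs $c/p$ evaluations, the same order as the crude Monte Carlo method.

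**Introduction.** Let $G$ be a $d$-dimensional standard normal vector and $f:\mathbb R^d\to\mathbb R_+$ a payoff. The number of samples used by the crude Monte Carlo method to compute $\mathbb E(f(G))$ with relative error $\varepsilon$ is governed by $V\varepsilon^{-2}$, where

$$V=\frac{\mathbb E(f^2(G))}{\mathbb E^2(f(G))}.\tag{0.1}$$

For the indicator of an event of probability $p$, one has $V=1/p$. In option pricing and in reliability, $V$ and $d$ are often both large. One would like a method which treats the payoff as a black box, needs no tuning, and has a cost that grows slowly with both quantities.

The classical remedy is to shift the mean of $G$. Glasserman, Heidelberger and Shahabuddin [16] select the shift by a large deviations argument. For log-concave payoffs, their choice is asymptotically optimal in a small noise limit with $d$ fixed. Arouna [1] learns the best shift by stochastic approximation. Jourdain and Lelong [20] make this step automatic by minimizing an empirical second moment, and they save time by confining the shift to a subspace supplied by the user. Two obstacles remain. The empirical criterion vanishes until some sample has a nonzero payoff, which takes about $1/p$ samples for an indicator. Moreover, even the best shift may be useless: it is zero whenever $f$ is even.

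Iterative schemes, such as subset simulation [2] and the cross-entropy method, are designed to reach rare events in stages. Little has been proved about their cost when $d\to\infty$ and $p\to0$ together. The high-dimensional analysis of the cross-entropy method in [4] assumes that $p$ stays bounded away from zero, and we refer to [3] for a recent account of the regime $p\to0$. For polyhedra, the methods of Genz [13], Botev [5] and Gessner, Kanjilal and Hennig [14] work well in practice, but come with no efficiency guarantee that is uniform over all instances.

Uniform guarantees are provided by the theory of volume computation, which began with Dyer, Frieze and Kannan [11]. Cousins and Vempala [9] compute the Gaussian measure of a convex set containing the unit ball with $d^3\varepsilon^{-2}$ membership tests, up to logarithms. In this theory a single sample costs about $d^2$ tests, even from a warm start [9, 23]. Bounds that are free, or nearly free, of the dimension are known for positive payoffs with a regular logarithm [17, 19]. They depend on Lipschitz constants of $\log f$, and so do not apply to indicators or to barrier options.

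In this paper we show that convexity alone allows a far smaller cost. Let $g$ be a convex function given as a black box, and let $p$ be a lower bound on $\mathbb P(g(G)\le0)$. At any fixed confidence level, our algorithm estimates this probability with relative error $\varepsilon$ from an expected number of evaluations at most

$$\sqrt d\;\varepsilon^{-2}\log^C\!\big(d/(p\varepsilon)\big).\tag{0.2}$$

Here and below, $C$ and $c$ denote positive absolute constants. For fixed $\varepsilon$ and $\log(1/p)\le d^{c}$, this is less than the cost of one finite difference gradient. If the level sets of $g$ are polyhedra with at most $m$ facets, the same algorithm, without being told so, uses at most

$$\varepsilon^{-2}\log^C\!\big(m/(p\varepsilon)\big)\tag{0.3}$$

evaluations. Neither bound involves a Lipschitz constant, an inner radius or a condition number, and no point of the event has to be supplied. For log-concave payoffs, $1/p$ is replaced by $V$. Finally, no bound like (0.3) holds for all convex functions. Uniformly in the dimension, the crude Monte Carlo method is optimal up to a constant factor.

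The algorithm is a splitting scheme, as in [2], driven by a new Markov chain. Like the reduced algorithm of [20], the chain works in a low-dimensional subspace. This subspace is random, being spanned by the current state and a few normal vectors. The chain combines a multidimensional version of elliptical slice sampling [26] with the proximal sampler [8, 22]. The fact that a random section sees a set of small measure, and its proof by hypercontractivity, are in the spirit of Klartag and Regev [21]. The same dimension reduction map is applied to polynomials in [15]. The bound (0.3) also requires a new inequality for polyhedra, which is a relative form of an estimate of Nazarov [27].

The first section introduces the chain and bounds its mixing time independently of $d$. The second section states the main results, and proves the geometric estimates and the lower bound. In the last section we describe the algorithm, bound its cost, and apply it to multivariate normal probabilities and to option pricing.

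## 1. Convergence of the sampler on random ellipsoids.

Let $\gamma_v$ be the law of $\sqrt v\,G$, and let $\gamma=\gamma_1$. Fix an integer $k\ge3$. We write $\mathbb B$ and $\mathbb S$ for the unit ball and the unit sphere of $\mathbb R^k$, $\sigma$ for the uniform probability on $\mathbb S$, and $e_1$ for the first basis vector. We set

$$\tau=e^{-\sqrt k/100}.$$

A *normal matrix* is a $d\times k$ matrix $\Xi$ with independent standard normal entries. For a Borel set $A\subset\mathbb R^d$, let $S_A=\sigma\{a:\Xi a\in A\}$. The first lemma says that the ellipsoid $\Xi\mathbb S$ measures $A$ correctly as soon as $k$ is of order $\log^2(1/\gamma(A))$.

LEMMA 1.1. *If $\Xi$ is a normal matrix and $\gamma(A)\ge\tau$, then $\mathbb P(|S_A-\gamma(A)|>\gamma(A)/2)\le1/6$.*

PROOF. Let $\alpha=\gamma(A)$ and $\lambda=2\log(1/\alpha)\le\sqrt k/50$. For $a,a'\in\mathbb S$, the vectors $\Xi a$ and $\Xi a'$ are standard normal with correlation $\rho=a\cdot a'$. Hence $\mathbb E S_A=\alpha$. By the two-function form of Gaussian hypercontractivity ([28], Chapter 11),

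$$\mathbb P(\Xi a\in A,\ \Xi a'\in A)\le\alpha^{2/(1+|\rho|)}\le\alpha^2e^{\lambda|\rho|}.$$

Under $\sigma\otimes\sigma$ one has $\mathbb E\rho^2=1/k$ and $\mathbb Ee^{s\rho}\le e^{s^2/2k}$. Therefore

$$\frac{\operatorname{Var}S_A}{\alpha^2}\le\lambda\,\mathbb E\big(|\rho|e^{\lambda|\rho|}\big)\le\frac{\lambda}{\sqrt k}\big(2e^{2\lambda^2/k}\big)^{1/2}\le\frac1{25},$$

and Chebyshev's inequality concludes the proof. □

Let $K$ be a closed convex set with $p=\gamma(K)>0$, and let $\pi_K=\gamma(\cdot\mid K)$. This is the importance sampling distribution with zero variance for $K$. Fix a step $\eta\in(0,1/2]$. Starting from $x\in K$, draw independent standard normal vectors $\xi_1,\dots,\xi_k$ and set

$$\begin{gathered}y=(1-\eta)x+\sqrt{\eta(1-\eta)}\,\xi_1,\qquad\Xi=\big(\sqrt\eta\,x-\sqrt{1-\eta}\,\xi_1,\ \xi_2,\dots,\xi_k\big),\\ D=\{a\in\mathbb B:\ y+\sqrt\eta\,\Xi a\in K\},\qquad S=\sigma(D\cap\mathbb S).\end{gathered}\tag{1.1}$$

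Note that $x=y+\sqrt\eta\,\Xi e_1$. The next state is $y+\sqrt\eta\,\Xi a$, where $a$ is drawn from $\sigma$ conditioned on $D\cap\mathbb S$. If $S=0$, the chain stays at $x$. We call this kernel $Q_K$.

PROPOSITION 1.2. *The kernel $Q_K$ is reversible with respect to $\pi_K$. For every measurable $h:K\to[0,1]$ and every $n\ge0$,*

$$\operatorname{Var}_{\pi_K}(Q_K^nh)\le e^{-n\eta/48}+\frac{2\tau}{\eta p}.$$

We shall use the following description of a stationary transition. Under $\mathbb P$, let $Y\sim\gamma_{1-\eta}$, a normal matrix $\Xi$ and $a\sim\sigma$ be independent. Set

$$X=Y+\sqrt\eta\,\Xi a,\qquad\mathbb P_K=\mathbb P(\,\cdot\mid X\in K).\tag{1.2}$$

Define $D$ and $S$ from $(Y,\Xi)$ as in (1.1). Under $\mathbb P_K$, the vector $X$ has law $\pi_K$, and the pair $(Y,\Xi)$ has density $S/p$ with respect to its law under $\mathbb P$. Given this pair, $a$ is uniform on $D\cap\mathbb S$.

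Choose measurably an orthogonal matrix $O_a$ with $O_ae_1=a$. Given $X=x$, the pair $(Y,\Xi O_a)$ has the law described in (1.1). Thus, up to a rotation of $\mathbb R^k$ exchanging the roles of $a$ and $e_1$, a transition started from $\pi_K$ amounts to redrawing $a$ given $(Y,\Xi)$ under $\mathbb P_K$.

The proof of the proposition needs two lemmas. For a finite measure $\mu$, let $\mathcal V(\mu,h)=\min_{z\in\mathbb R}\int(h-z)^2d\mu$.

LEMMA 1.3. *Let $A$ be a Borel set and $h:A\to[0,1]$ be measurable. Let $\Xi$ be a normal matrix, and let $\mu_\Xi$ be the restriction to $A$ of the image of $\sigma$ under $\Xi$. Then*

$$\mathbb E\,\mathcal V(\mu_\Xi,h)\ge\tfrac1{48}\mathcal V(\gamma|_A,h)-\tfrac{\tau}{24}.$$

PROOF. Let $\alpha=\gamma(A)$. If $\alpha<2\tau$, the right-hand side is negative. Otherwise, let $z$ be a median of $h$ under $\gamma(\cdot\mid A)$. Set $B=A\cap\{h\le z\}$ and $A_t=A\cap\{h>z+t\}$. When $S_A>0$,

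$$\mathcal V(\mu_\Xi,h)=\frac1{S_A}\iint\big((h(x)-h(x'))^+\big)^2d\mu_\Xi\,d\mu_\Xi\ge\int_0^12t\,\frac{S_BS_{A_t}}{S_A}\,dt.$$

Suppose that $\gamma(A_t)\ge\tau$. By Lemma 1.1, with probability at least $1/2$ we have simultaneously $S_B\ge\alpha/4$, $S_A\le3\alpha/2$ and $S_{A_t}\ge\gamma(A_t)/2$. So the expectation of the last ratio is at least $(\gamma(A_t)-\tau)/24$. This bound is trivial if $\gamma(A_t)<\tau$. Integrating in $t$ gives

$$24\,\mathbb E\,\mathcal V(\mu_\Xi,h)\ge\int_A\big((h-z)^+\big)^2d\gamma-\tau.$$

The same holds for $(z-h)^+$, and it remains to average the two inequalities. □

The second lemma is the contraction estimate for the forward step of the proximal sampler, due to Chen, Chewi, Salim and Wibisono [8]. We recall the argument.

LEMMA 1.4. *For bounded measurable $h$, $\ \mathbb E_K\operatorname{Var}_K(h(X)\mid Y)\ge\eta\operatorname{Var}_{\pi_K}(h)$.*

PROOF. By (1.1), observing $Y$ amounts to observing $X+\sqrt s\,\xi$, with $\xi$ an independent standard normal vector and $s=\eta/(1-\eta)$. For $u>0$, let $\rho_u=\pi_K*\gamma_u$ and define $h_u$ by $h_u\rho_u=(h\pi_K)*\gamma_u$. Both convolutions solve the heat equation, so

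$$\frac d{du}\operatorname{Var}_{\rho_u}(h_u)=-\int|\nabla h_u|^2d\rho_u.$$

The Poincaré constant of $\pi_K$ is at most $1$ by [6], hence that of $\rho_u$ is at most $1+u$. It follows that $\operatorname{Var}_{\rho_s}(h_s)\le\operatorname{Var}_{\pi_K}(h)/(1+s)$. The left-hand side is the variance of $\mathbb E_K(h(X)\mid Y)$, and $1/(1+s)=1-\eta$. □

PROOF OF PROPOSITION 1.2. We have $Q_Kh(X)=\mathbb E_K(\mathbb E_K(h(X)\mid Y,\Xi)\mid X)$. So $Q_K$ is self-adjoint on $L^2(\pi_K)$, with spectrum in $[0,1]$. Apply Lemma 1.3, given $Y$, to the set $(K-Y)/\sqrt\eta$, and then apply Lemma 1.4:

$$\begin{aligned}\langle h,h-Q_Kh\rangle&=\mathbb E_K\operatorname{Var}_K(h(X)\mid Y,\Xi)\\&\ge\frac1{48}\mathbb E_K\operatorname{Var}_K(h(X)\mid Y)-\frac\tau{24p}\ \ge\ \frac\eta{48}\operatorname{Var}_{\pi_K}(h)-\frac\tau{24p}.\end{aligned}$$

Since $Q_K^2\le Q_K$, this yields $\operatorname{Var}(Q_Kh)\le(1-\eta/48)\operatorname{Var}(h)+\tau/(24p)$. The function $Q_Kh$ again takes its values in $[0,1]$, so the inequality can be iterated. □

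## 2. Upper and lower bounds on the cost.

By Proposition 1.2, the chain mixes in about $1/\eta$ steps with an ellipsoid of polylogarithmic dimension. What limits $\eta$ is the cost of simulating one transition. We shall see that this cost depends on how much $\gamma(K)$ increases when the variance of $G$ is slightly lowered.

DEFINITION 2.1. The *sensitivity* of a Borel set $K$ with $\gamma(K)>0$ is

$$\kappa(K)=\min\{\kappa\ge2:\ \gamma_v(K)\le2\gamma(K)\text{ for all }v\in[1-1/\kappa,1]\}.$$

A function $g:\mathbb R^d\to\mathbb R$ is a *score* if:

- the sets $K_t=\{g\le t\}$ are closed and convex;
- $\mathbb P(g(G)=t)=0$ whenever $\mathbb P(g(G)<t)>0$.

For a score we set $F(t)=\gamma(K_t)$ and $\kappa_L(g)=\sup\{\kappa(K_t):F(t)\ge e^{-5L}\}$.

Every convex function is a score, because $F$ is then log-concave and hence continuous in the interior of $\{F>0\}$. Costs are counted in exact real arithmetic, and drawing a uniform or a normal variable is one operation.

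THEOREM 2.2. *There is an algorithm with the following property. Its inputs are $d$, a number $L\ge1$, two numbers $\varepsilon,\beta\in(0,1/16]$, and a black box evaluating a score $g$. It returns a distribution function $\hat F$ with finitely many jumps such that, with probability at least $1-\beta$,*

$$\forall t\in\mathbb R\qquad(1-\varepsilon)F(t)\mathbf 1_{\{F(t)\ge e^{-L}\}}\le\hat F(t)\le(1+\varepsilon)F(t).\tag{2.1}$$

*With $\kappa=\kappa_L(g)$, the expected number of evaluations of $g$ is at most*

$$\frac\kappa{\varepsilon^2}\Big(L+\log\frac\kappa{\varepsilon\beta}\Big)^C.\tag{2.2}$$

*The expected number of other operations is at most $d$ times (2.2).*

The proof is given in Section 3. The algorithm does not need to know $\kappa$. To estimate $p=F(0)>0$, one does not need to know a suitable $L$ either. Run the algorithm for $L=1,2,4,\dots$, with $\beta2^{-L}$ in place of $\beta$, until $\hat F(0)\ge2e^{-L}$. With probability at least $1-\beta$, this stops with $L\le2\log(3/p)$ and with relative error at most $\varepsilon$.

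COROLLARY 2.3. *Let $f=\phi\circ g$, where $g$ is a score and $\phi:\mathbb R\to\mathbb R_+$ is nonincreasing, left-continuous and tends to $0$ at $+\infty$. When (2.1) holds,*

$$\Big|\int\phi\,d\hat F-\mathbb E(f(G))\Big|\le\varepsilon\,\mathbb E(f(G))+e^{-L/2}\sqrt{\mathbb E(f^2(G))}.$$

*In particular, the relative error is at most $2\varepsilon$ if $L\ge\log(V/\varepsilon^2)$.*

PROOF. Write $\phi(u)=\nu([u,\infty))$ for a positive measure $\nu$. Then $\mathbb E(f(G))=\int F\,d\nu$ and $\int\phi\,d\hat F=\int\hat F\,d\nu$. Let $T=\{t:F(t)<e^{-L}\}$, so that $\mathbb P(g(G)\in T)\le e^{-L}$. We have $\int_TF\,d\nu\le\mathbb E(f(G)\mathbf 1_{\{g(G)\in T\}})$. Conclude by (2.1) and the Cauchy–Schwarz inequality. □

EXAMPLE. A positive log-concave payoff is covered by taking $g=-\log f$ and $\phi(t)=e^{-t}$. More generally, let $f$ be log-concave and upper semicontinuous. Suppose that a convex function $\chi:\mathbb R^d\to\mathbb R$ describes its support, in the sense that $f=0$ on $\{\chi>0\}$ and $f>0$ almost everywhere on $\{\chi\le0\}$. Then

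$$g=\chi\,\mathbf 1_{\{\chi>0\}}-f\tag{2.3}$$

is a score, since $\gamma\{\chi\le t\}$ and $\gamma\{f\ge e^{-t}\}$ are log-concave in $t$. Moreover $f=\phi\circ g$ with $\phi(t)=(-t)^+$.

The next theorem bounds the sensitivity. Applied with $5L$ in place of $L$, its first two parts turn (2.2) into (0.2) and (0.3).

THEOREM 2.4. *Let $L\ge1$, and let $K\subset\mathbb R^d$ be a Borel set with $\gamma(K)\ge e^{-L}$.*

(i) *One always has $\kappa(K)\le3\sqrt{dL}$.*

(ii) *If $K$ is an intersection of $m$ closed half-spaces, then $\kappa(K)\le CL(L+\log m)^2$.*

(iii) *Let $u_1,\dots,u_m,e$ be unit vectors with $u_i\cdot e\ge\rho>0$ for all $i$. Assume that $x'\in K$ whenever $x\in K$ and $u_i\cdot x'\le u_i\cdot x$ for all $i$. Then $\kappa(K)\le C\rho^{-1}\sqrt{L(L+\log m)}$.*

In view of (ii) and (iii), one might hope that a better algorithm has a cost polynomial in $L$ and $\log d$ for all convex functions. This is false.

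THEOREM 2.5. *Let $L\ge C$ and $d\ge e^{CL^3}$. Consider the convex functions $g:\mathbb R^d\to\mathbb R$ with $\mathbb P(g(G)\le0)\ge e^{-L}$. Suppose that, for each of them, a randomized algorithm based on evaluations of $g$ returns this probability with relative error at most $1/2$, with probability at least $9/10$. Then its expected number of evaluations is at least $ce^L$ for one of them.*

The crude Monte Carlo method solves this problem with $Ce^L$ evaluations, so the bound is sharp.

### 2.1. *The general case and the monotonic case.*

For a Borel set $K$ of positive measure, let

$$\Delta(K)=d-\mathbb E(|G|^2\mid G\in K).$$

Differentiating the normal density gives $-\frac d{dv}\log\gamma_v(K)=\Delta(K/\sqrt v)/(2v)$.

LEMMA 2.6. *Let $\Delta_0>0$. If $\Delta(sK)\le\Delta_0$ for every $s\ge1$ such that $\gamma(sK)\ge\gamma(K)$, then $\kappa(K)\le\max(2,\Delta_0/\log2)$.*

PROOF. Suppose that $\gamma_{v_1}(K)>2\gamma(K)$ for some $v_1\in[1/2,1]$. Let $v_2\le1$ be the first $v>v_1$ with $\gamma_v(K)=\gamma(K)$. On $[v_1,v_2]$, the derivative of $-\log\gamma_v(K)$ is at most $\Delta_0$. Hence $\log2<(1-v_1)\Delta_0$. □

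PROOF OF THEOREM 2.4(i) AND (iii). For every set of measure at least $e^{-L}$ and every $\lambda>0$, Jensen's inequality gives

$$\lambda\Delta\le L+\log\mathbb Ee^{\lambda(d-|G|^2)}\le L+d\lambda^2.$$

Thus $\Delta\le2\sqrt{dL}$, and (i) follows from Lemma 2.6.

For (iii), let $p=\gamma(K)$, $\theta=\sqrt{2(L+\log4m)}$ and $t=1/(4\sqrt L)$. Then $\mathbb P(\max_iu_i\cdot G>\theta)\le p/4$. Let $0\le1-v\le\rho t/\theta$. If $\max_iu_i\cdot G\le\theta$, then $u_i\cdot(G-te)\le u_i\cdot\sqrt v\,G$ for all $i$. Hence $\gamma_v(K)\le\gamma(K+te)+p/4$. By Hölder's inequality with exponent $q=8L$,

$$\gamma(K+te)=\mathbb E\big(\mathbf 1_K(G)\exp(-t\,e\cdot G-t^2/2)\big)\le p^{1-1/q}\exp(qt^2/2)\le\exp(3/8)\,p.$$

So $\gamma_v(K)\le2p$, and $\kappa(K)\le\theta/(\rho t)$. □

### 2.2. *The case of polyhedra.*

Part (ii) of Theorem 2.4 follows from Lemma 2.6 and the next result.

PROPOSITION 2.7. *If $K$ is an intersection of $m$ closed half-spaces and $\gamma(K)\ge e^{-L}$ with $L\ge1$, then*

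$$\Delta(K)\le\operatorname{tr}\big(I_d-\operatorname{Cov}(\pi_K)\big)\le CL(L+\log m)^2.$$

Up to normalization, $\gamma(K)\Delta(K)$ is the total convex influence of De, Nadimpalli and Servedio, for which Nazarov's method gives a bound of order $\log m$ [10, 27]. Such a bound loses the factor $1/\gamma(K)$, which is the very cost we are trying to avoid. Proposition 2.7 replaces this factor by a power of its logarithm. The satisfiability coding lemma [29] is a discrete statement of the same kind.

The proof compares the trace above with its analogue after a noisy observation of the point. We need an elementary lemma.

LEMMA 2.8. *Let $\psi:\mathbb R_+\to[0,1]$ be log-concave, and proportional to a probability density with mean $\bar t$. If $\psi(t_0)\ge e^{-U}$ with $U>0$, then $t_0\le(6+4U)\bar t$.*

PROOF. By Markov's inequality, the density is at least $1/(4\bar t)$ at some $t_1\le2\bar t$. Assume that $t_0>t_1$. Since $\psi(t_0)\ge e^{-U}\psi(t_1)$, log-concavity on $[t_1,t_0]$ gives

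$$1\ge\frac{t_0-t_1}{4\bar t}\int_0^1e^{-Uz}dz\ge\frac{t_0-t_1}{4\bar t(1+U)}.\qquad\square$$

PROOF OF PROPOSITION 2.7. Write $K=\{\ell_i\ge0,\ i\le m\}$, where the functions $\ell_i(x)=b_i-u_i\cdot x$ are distinct and $|u_i|=1$. Let $p=\gamma(K)$, let $\mu$ be the mean of $\pi_K$, and let $\Theta=\operatorname{tr}(I_d-\operatorname{Cov}(\pi_K))$. Then $\Delta(K)=\Theta-|\mu|^2\le\Theta$. We shall use twice the following consequence of Jensen's inequality:

$$|\mathbb E(G\mid G\in A)|^2\le2\log(1/\gamma(A)).\tag{2.4}$$

*Step 1: two sums over the facets.* Set $R=L+\log m$ and $s=(10^4R)^{-2}$. Write $X=Y+\sqrt s\,Z$, with $Y\sim\gamma_{1-s}$ and $Z\sim\gamma$ independent. As in (1.2), let $\mathbb P_K$ denote conditioning on $X\in K$. Let $\varphi_y$ be the density of $\mathcal N(y,sI_d)$, and define

$$\begin{gathered}h(y)=\int_K\varphi_y,\qquad\mu_y=\mathbb E_K(X\mid Y=y),\qquad\Theta(y)=\operatorname{tr}\big(I_d-\operatorname{Cov}_K(Z\mid Y=y)\big),\\ q_i(y,t)=\int_{K\cap\{\ell_i=t\}}\varphi_y\,d\mathcal H^{d-1},\qquad w_i=\mathbb E\,q_i(Y,0).\end{gathered}$$

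Thus $w_i$ is the integral of the standard normal density over the $i$th facet. Apply the divergence theorem on $K$ to the field $(x-\mu_y)\varphi_y(x)$, and likewise with $\mu$ and the standard normal density. This gives

$$h(y)\Theta(y)=\sum_i\ell_i(\mu_y)\,q_i(y,0),\qquad p\,\Theta=\sum_i\ell_i(\mu)\,w_i.\tag{2.5}$$

All the terms of these sums are nonnegative.

Under $\mathbb P_K$ we have $Z=\sqrt s\,X-\sqrt{1-s}\,\xi$, with $\xi$ standard normal and independent of $X$. So $d-\mathbb E_K|Z|^2=s\Delta(K)\le s\Theta$. By (2.4) and Jensen's inequality,

$$\mathbb E_K|\mathbb E_K(Z\mid Y)|^2\le2\,\mathbb E_K\log\frac1{h(Y)}\le2\log\frac1p\le2L.$$

Hence $\mathbb E_K\Theta(Y)\le s\Theta+2L$. By (2.5), this reads

$$\sum_i\mathbb E\big(\ell_i(\mu_Y)\,q_i(Y,0)\big)\le p\,(s\Theta+2L).\tag{2.6}$$

We claim that

$$\ell_i(\mu)w_i\ge p/m\quad\Longrightarrow\quad\mathbb E\big(\ell_i(\mu_Y)\,q_i(Y,0)\big)\ge2s\,\ell_i(\mu)w_i.\tag{2.7}$$

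The remaining facets contribute at most $p$ to $p\,\Theta$. Therefore (2.5)–(2.7) give $2s(\Theta-1)\le s\Theta+2L$, that is, $\Theta\le2+2L/s$. This is the announced bound.

*Step 2: proof of (2.7).* Fix such a facet, drop the index $i$, and put $\bar\ell=\ell(\mu)$. Since $w\le e^{-b^2/2}$, inequality (2.4) gives $\bar\ell\le\sqrt{2\log(1/w)}+\sqrt{2L}$. Consequently

$$e^{-R}\le\bar\ell w\le\sqrt w\,(1+\sqrt{2L})\le\sqrt w\,e^{L},$$

and $w\ge e^{-4R}$. The number $T=\log(6/(w\sqrt s))$ thus lies in $[1,16R]$.

Let $\tilde q=\sqrt{2\pi s}\,q$. Then $\tilde q\le1$, and $\tilde q$ is jointly log-concave in $(y,t)$ by Prékopa's theorem. The function $t\mapsto\mathbb E\tilde q(Y,t)$ is proportional to the density of $\ell(X)$ under $\mathbb P_K$, which is log-concave with mean $\bar\ell$. A log-concave density on $\mathbb R$ is at least $1/e$ times its supremum at its mean [12]. So

$$\mathbb E\tilde q(Y,0)=6\sqrt{2\pi}\,e^{-T}\ge15e^{-T},\qquad\mathbb E\tilde q(Y,\bar\ell)\ge5e^{-T}.$$

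It follows that the set $B=\{y:\tilde q(y,\bar\ell)\ge e^{-T}\}$ satisfies $\mathbb P(Y\in B)\ge e^{-T}$. Let

$$A=\{y:\ \tilde q(y,0)\ge e^{-T},\ \operatorname{dist}(y,B)<3\sqrt T\}.$$

By Gaussian concentration, $\mathbb P(Y\in B)\,\mathbb P(\operatorname{dist}(Y,B)\ge r)\le e^{-r^2/4}$. Hence $\mathbb E(\tilde q(Y,0)\mathbf 1_{\{Y\notin A\}})\le2e^{-T}$, and

$$\mathbb E\big(q(Y,0)\mathbf 1_{\{Y\in A\}}\big)\ge w/2.\tag{2.8}$$

Let $y\in A$, and choose $y'\in B$ with $|y'-y|\le3\sqrt T$. Put $z=\sqrt s\,(y'-y)$ and $t_0=\sqrt s\,\bar\ell$. The point $(y+z,t_0)$ lies on the segment from $(y,0)$ to $(y',\bar\ell)$, so $\tilde q(y+z,t_0)\ge e^{-T}$. The identity $\varphi_{y+z}^2=\varphi_y\varphi_{y+2z}e^{|z|^2/s}$ and the Cauchy–Schwarz inequality give

$$e^{-2T}\le\tilde q(y+z,t_0)^2\le\tilde q(y,t_0)\,\tilde q(y+2z,t_0)\,e^{9T}\le\tilde q(y,t_0)\,e^{9T}.$$

Now $\tilde q(y,\cdot)$ is proportional to a density with mean $\ell(\mu_y)$. Lemma 2.8 with $U=11T$ yields $\ell(\mu_y)\ge\sqrt s\,\bar\ell/(50T)$. By (2.8), the expectation in (2.7) is at least $\sqrt s\,\bar\ell w/(100T)$. This is at least $2s\,\bar\ell w$, because $200\,T\le10^4R$. □

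### 2.3. *The lower bound.*

We superpose many of Nazarov's random polyhedra [27] at widely separated scales. Such polyhedra are also used for lower bounds in [7, 10]. Here an evaluation shows only the finest scale at which a constraint is violated. Repairing that violation requires a move so long that all the finer scales have to be solved again.

PROOF OF THEOREM 2.5. Let $\ell=\lfloor L\rfloor-3$. All asymptotic statements refer to $\ell\to\infty$. Set

$$\Lambda=\lceil e^\ell\rceil,\quad J=\ell^2,\quad n=\lfloor e^{\ell-10}\rfloor,\quad b_j=\Lambda^{10(J+1-j)},\quad\lambda_j=b_1^{-2}\Lambda^{-3j}\qquad(0\le j\le J).$$

The assumption on $d$ ensures that $d\ge\Lambda^4\lambda_J^{-2}$. Let $\bar\Phi$ be the normal tail function. Let $\Pi_1,\dots,\Pi_J$ be independent Poisson processes on $\mathbb R^d$ with intensities $\nu_j=\gamma/(\ell\,\bar\Phi(b_j))$. For a unit vector $u$, let

$$H_j(u)=\{w:w\cdot u>b_j\},\qquad\zeta_j(u)=\max_{w\in\Pi_j}b_j(w\cdot u-b_j)^+,$$

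where an empty maximum is $0$. Define

$$\Psi_0(x)=|x|\Big(1+\max_j\lambda_j\zeta_j(x/|x|)\Big),\qquad\Psi_1(x)=\max\big(\Psi_0(x),(1+d^{-1/2})|x|\big).$$

The function $\Psi_0$ is the maximum of $|x|$ and of the finitely many functions $(1-\lambda_jb_j^2)|x|+\lambda_jb_j\,w\cdot x$. So $g_0=\Psi_0-\sqrt d$ and $g_1=\Psi_1-\sqrt d$ are convex. Let $p_\iota=\gamma\{g_\iota\le0\}$ for $\iota=0,1$.

For unit vectors $u,u'$ and $t>0$, we have $\nu_j(H_j(u))=1/\ell$ and

$$\nu_j\{0<b_j(w\cdot u-b_j)<t\}\le\frac{2t}\ell,\qquad\nu_j(H_j(u)\cap H_j(u'))\le\frac1\ell e^{-b_j^2|u-u'|^2/8}.\tag{2.9}$$

The first bound holds because the normal density at $b\ge1$ is at most $2b\,\bar\Phi(b)$. For the second, note that $w\cdot(u+u')>2b_j$ on the intersection, and use $\bar\Phi(b')\le\bar\Phi(b)e^{-(b'^2-b^2)/2}$ for $b'\ge b\ge0$.

*Step 1: the two probabilities differ.* Let $\omega$ and $\omega'\ge\omega$ be the proportions of the unit sphere of $\mathbb R^d$ on which $\max_j\zeta_j=0$ and $\max_j\zeta_j<\ell^{-2}$, respectively. Then $\mathbb E\omega=e^{-\ell}$, and $\mathbb E\omega'\le e^{-\ell+2/\ell}$ by (2.9). The probability that all the $\zeta_j$ vanish at both $u$ and $u'$ is

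$$e^{-2\ell}\exp\Big(\sum_j\nu_j(H_j(u)\cap H_j(u'))\Big).$$

Two independent uniform unit vectors are at distance less than $1$ with probability at most $e^{-d/8}$. So (2.9) gives $\mathbb E\omega^2=(1+o(1))e^{-2\ell}$. Hence $e^\ell\omega$ and $e^\ell\omega'$ tend to $1$ in probability.

Let $r_d=\mathbb P((1+d^{-1/2})|G|\le\sqrt d)$, which tends to $\bar\Phi(\sqrt2)=0.078\ldots$ In polar coordinates,

$$p_0\ge\omega\,\mathbb P(|G|\le\sqrt d),\qquad\omega r_d\le p_1\le\omega'r_d+\mathbb P\big((1+\lambda_J\ell^{-2})|G|\le\sqrt d\big).$$

By Chebyshev's inequality, the last term is at most $C\ell^4/(d\lambda_J^2)=o(e^{-\ell})$. So, with probability $1-o(1)$,

$$p_0\ge0.49\,e^{-\ell},\qquad e^{-L}\le0.07\,e^{-\ell}\le p_1\le0.09\,e^{-\ell}.\tag{2.10}$$

*Step 2: a truncated black box.* By homogeneity, we may assume that the queries are unit vectors $u$ and that the answers are $\Psi_\iota(u)$. Let $j(u)$ be the least $j$ with $\zeta_j(u)\ge1/\ell$, and let $j(u)=J+1$ if there is none. We run the algorithm for at most $n$ queries, with the answers

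$$1+\max_{j\le j(u)\wedge J}\lambda_j\zeta_j(u).\tag{2.11}$$

Orthonormalize the successive queries, and complete the result by a fixed rule into an orthonormal family $v_1,\dots,v_n$. Let $E$ be its span and $P_E$ the orthogonal projection onto $E$.

Condition on the internal randomness of the algorithm and on the cardinalities of the $\Pi_j$. The points $w$ are then independent standard normal vectors, and each $v_i$ is a function of the products $w\cdot v_{i'}$ with $i'<i$. So all the products $w\cdot v_i$ are independent standard normal variables. Chernoff's bound with parameter $(1-b_j^{-2})/2$ shows that the expected number of $w\in\Pi_j$ with $|P_Ew|^2>b_j^2+\Lambda^2$ is at most $10\,b_j^{n+1}e^{-\Lambda^2/4}$. Hence the event

$$\Omega_1=\{|P_Ew|^2\le b_j^2+\Lambda^2\text{ for all }j\text{ and all }w\in\Pi_j\}$$

fails with probability $o(\Lambda^{-4})$. This event has two consequences.

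First, $\zeta_j\le\Lambda^2/2$ on the unit sphere of $E$. A value $\lambda_j\zeta_j(u)\ge\lambda_j/\ell$ therefore dominates $d^{-1/2}$ and all the $\lambda_{j'}\zeta_{j'}(u)$ with $j'>j$. So, on $\Omega_1$,

$$j(u)\le J\quad\Longrightarrow\quad\text{the answer (2.11) equals both }\Psi_0(u)\text{ and }\Psi_1(u).\tag{2.12}$$

Second, let $u,u'\in E$ be unit vectors and let $w\in\Pi_j\cap H_j(u)$. The component of $P_Ew$ orthogonal to $u$ has norm at most $\Lambda$, and $w\cdot u\le2b_j$. Hence $w\cdot u'\ge w\cdot u-b_j|u-u'|^2-\Lambda|u-u'|$. So, on $\Omega_1$,

$$\zeta_j(u)\ge2/\ell\ \text{ and }\ |u-u'|\le\Lambda^{-2}/b_j\quad\Longrightarrow\quad\zeta_j(u')\ge1/\ell.\tag{2.13}$$

The answer (2.11) can be computed by *inspecting* $u$ at the levels $j=1,\dots,j(u)\wedge J$ in turn, where an inspection reveals $\Pi_j\cap H_j(u)$. Given all previous inspections, $\Pi_j$ is still a Poisson process with intensity $\nu_j$ outside the half-spaces already inspected at level $j$.

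Call an inspection of $u$ at level $j$ *isolated* if $u$ is at distance at least $4\sqrt\ell/b_j$ from all the queries previously inspected at that level. By (2.9), an isolated inspection finds $\zeta_j(u)\ge2/\ell$ with conditional probability at least

$$1-\exp\Big(-\frac1\ell\Big(1-\frac4\ell-ne^{-2\ell}\Big)\Big)\ge\frac1\ell-\frac6{\ell^2}=:\alpha.\tag{2.14}$$

*Step 3: counting cubes.* Identify $E$ with $\mathbb R^n$ through the basis $(v_i)$. The coordinates of a query are known as soon as it is made. For $0\le j\le J$, let $\mathcal P_j$ be the grid of cubes of side $\Lambda^7/b_j$. Translate all these grids by one independent vector, uniform in a cube of $\mathcal P_J$. The grids are nested, and the cubes of $\mathcal P_{j-1}$ have diameter at most $\Lambda^{-2}/b_j$.

Two queries at distance less than $4\sqrt\ell/b_j$ fall in different cubes of $\mathcal P_j$ with probability at most $4\sqrt{n\ell}\,\Lambda^{-7}$. Let $\Omega$ be the event that $\Omega_1$ holds and that no such separation occurs. A union bound gives $\mathbb P(\Omega^c)\le\Lambda^{-4}$ for large $\ell$.

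We say that a cube of $\mathcal P_j$ is:

- *opened* if it contains a query with $j(u)\ge j$;
- *blocked* if it is opened and the first such query has $\zeta_j(u)\ge2/\ell$;
- *passed* if it contains a query with $j(u)>j$.

Let $O_j$, $B_j$ and $M_j$ be the numbers of such cubes. For $j=0$ we only use $M_0\le n$. Let $j\ge1$. On $\Omega$, the first inspection at level $j$ in each opened cube is isolated. By (2.14), and since $O_j\ge M_j$,

$$\mathbb EB_j\ge\alpha\,\mathbb EM_j-n\Lambda^{-4}.$$

Each opened cube of $\mathcal P_j$ contains a passed cube of $\mathcal P_{j-1}$. On $\Omega$, by (2.13), a cube which is both blocked and passed contains at least two. There are at least $B_j+M_j-O_j$ cubes of the latter kind. So $M_{j-1}\ge B_j+M_j$ on $\Omega$, and

$$\mathbb EM_{j-1}\ge(1+\alpha)\,\mathbb EM_j-3n\Lambda^{-4}.$$

Since $(1+\alpha)^{-J}\le e^{7-\ell}$, we obtain $\mathbb EM_J\le e^{-3}+o(1)$.

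*Step 4: conclusion.* On $\Omega\cap\{M_J=0\}$, every query has $j(u)\le J$. By (2.12), the runs on $g_0$ and on $g_1$, made with the same internal randomness and stopped after $n$ queries, therefore coincide with probability at least $1-e^{-3}-o(1)$.

Suppose that the expected number of evaluations were at most $n/20$ for every admissible function. When (2.10) holds, each stopped run would succeed with probability at least $0.85$. Both would then succeed with probability at least $0.7-o(1)$. By (2.10), two successful runs have different outputs. This is a contradiction for large $\ell$, and $n/20\ge ce^L$. □

## 3. Implementation and applications.

We now prove Theorem 2.2. We first explain how to simulate $Q_K$, and then insert the chain in a splitting scheme.

### 3.1. *Simulating one transition.*

The set $D$ in (1.1) is a compact convex subset of $\mathbb R^k$. When $K=K_t$, testing membership in $D$ takes one evaluation of $g$. We use the following classical result. It goes back to [11], and is obtained in this form by rounding the body ([18], Chapter 4) and running the hit-and-run walk from its center [24].

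THEOREM A. *There is an algorithm with the following property. Given a membership test for a convex body $D\subset\mathbb B$, a ball of radius $r$ contained in $D$, and $\delta\in(0,1/2)$, it returns a point whose law is within total variation distance $\delta$ of the uniform law on $D$. It uses at most $(k\log(2/r\delta))^C$ tests and operations.*

This gives points of $D$, whereas we need points of the nonconvex set $D\cap\mathbb S$. Algorithm 1 obtains them by projecting from a point which is well inside $\mathbb B$.

---

**Algorithm 1** One transition of $Q_K$ from $x$

1. Construct $y$, $\Xi$ and $D$ as in (1.1).
2. Draw $b$ uniformly in $D$. If $|b-e_1|<1/2$, abort. Otherwise set $o=(e_1+b)/2$.
3. Draw $b'$ uniformly in $D$, and let $a$ be the point where the half-line from $o$ through $b'$ meets $\mathbb S$.
4. If $a\in D$, return $y+\sqrt\eta\,\Xi a$ with probability $1/(32(1-o\cdot a))$. If nothing is returned, go back to step 3.

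---

LEMMA 3.1. *Let $0<p_0\le\gamma(K)$ and $\delta\in(0,1/2)$ satisfy $32e^{-k/3}\le\delta^2p_0$, and let $r=\delta^3p_0^2/(2k^{5/2})$. Call a run of Algorithm 1 regular if*

$$S\ge\delta p_0,\qquad B((1-r)e_1,r)\subset D,\qquad|b-e_1|\ge1/2.$$

(i) *In a regular run, given $(y,\Xi,b)$, the accepted point $a$ is uniform on $D\cap\mathbb S$.*

(ii) *If $x\sim\pi_K$, the run is regular with probability at least $1-3\delta$.*

(iii) *If $x\sim\pi_K$ and $\eta\le1/\kappa(K)$, the number of uniform points drawn in $D$, counted as zero for an irregular run, has expectation at most $65$.*

PROOF. Let $W=\operatorname{vol}(D)/\operatorname{vol}(\mathbb B)$ and $p=\gamma(K)$. If $|b-e_1|\ge1/2$, the parallelogram identity gives $|o|\le31/32$, so step 4 is well defined.

The cone with apex $o$ over a surface element $da$ of $D\cap\mathbb S$ lies in $D$. Its volume is $(1-o\cdot a)\operatorname{vol}(\mathbb B)\,\sigma(da)$. So one trial accepts a point of $da$ with probability $\sigma(da)/(32W)$. This proves (i), and shows that the mean number of trials is $32W/S$.

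If $x\sim\pi_K$, we may use the description (1.2). When $\eta\le1/\kappa(K)$,

$$\mathbb E_K\Big(\frac WS\Big)\le\frac{\mathbb EW}p=\frac1p\int_0^1ks^{k-1}\gamma_{1-\eta+\eta s^2}(K)\,ds\le2.$$

This proves (iii).

For (ii), note first that $\mathbb P_K(S<\delta p_0)\le\delta$, because $(Y,\Xi)$ has density $S/p$. Assume from now on that $S\ge\delta p_0$.

The cap $\{a\in\mathbb S:|a-e_1|<1/2\}$ has measure at most $e^{-k/3}<S$. So $D$ contains a point at distance at least $1/2$ from $e_1$. Using this point as $b$ in the computation above shows that $S/(32W)\le1$. Hence step 2 aborts with probability at most $2^{-k}/W\le\delta$.

It remains to check the condition on the ball. A slab of width $z$ has $\sigma$-measure at most $z\sqrt k$, so every width of $D$ is at least $S/\sqrt k$. By John's theorem, $D$ contains a ball of radius $r_0=S/(2k^{3/2})>r$.

We now use the rolling ball argument of [30]. Let $D_r=\{z:B(z,r)\subset D\}$, and let $\Gamma$ be the set of points of $\partial D$ at distance exactly $r$ from $D_r$. The nearest point projection onto $D_r$ is $1$-Lipschitz and maps $\Gamma$ onto $\partial D_r$. Also, $D_r$ contains a translate of $(1-r/r_0)D$. Surface area is monotone on convex bodies, so

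$$\mathcal H^{k-1}(\Gamma)\ge(1-r/r_0)^{k-1}\mathcal H^{k-1}(\partial D)\qquad\text{and}\qquad\sigma\big((D\cap\mathbb S)\setminus\Gamma\big)\le kr/r_0.$$

If $a\in\Gamma\cap\mathbb S$, then $a$ belongs to a ball of radius $r$ contained in $D\subset\mathbb B$, and this ball must be $B((1-r)a,r)$. In (1.2), the role of $e_1$ is played by a uniform point of $D\cap\mathbb S$. So the condition fails with probability at most $kr/(r_0S)\le\delta$. □

### 3.2. *The splitting algorithm.*

The algorithm makes independent attempts with $\eta=1/2,1/4,\dots$, and stops at the first attempt which is not aborted. A step that is too long shows up as an excessive number of rejections in Algorithm 1, and does not affect accuracy. This is why $\kappa$ need not be known.

An attempt uses the following parameters, where $C_0$ is a large absolute constant:

$$\begin{gathered}J=\lceil3L\rceil,\qquad p_0=e^{-5L},\qquad\beta'=\beta\eta,\qquad\delta=(\varepsilon\beta'/L)^{C_0},\\ N=\Big\lceil\frac{32J^2}{\varepsilon^2}\log\frac{4J}{\beta'}\Big\rceil,\qquad R=\Big\lceil3\log\frac1\delta\Big\rceil,\qquad n=\Big\lceil\frac{48}\eta\log\frac2{\delta^2}\Big\rceil,\\ k=\Big\lceil10^4\log^2\frac4{\eta p_0\delta^2}\Big\rceil,\qquad M=NJ^2Rn.\end{gathered}$$

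They satisfy the condition $32e^{-k/3}\le\delta^2p_0$ of Lemma 3.1.

Let $K'\subset K$. A *descent* from $K$ to $K'$ runs $Q_K$ in blocks of $n$ transitions and returns the first endpoint of a block which lies in $K'$. It aborts if there is none among the first $R$ blocks.

---

**Algorithm 2** One attempt with step $\eta$

1. Set $t_0=+\infty$ and $K_{t_0}=\mathbb R^d$.
2. For $j=0,\dots,J-1$:
   - Generate $N$ points independently. Each starts from $\gamma$ and goes through the descents $K_{t_0}\to K_{t_1}\to\dots\to K_{t_j}$.
   - Let $F_j$ be the empirical distribution function of their scores, and let $t_{j+1}=\min\{t:F_j(t)\ge1/2\}$.
3. Return $\hat F(t)=F_0(t_1)\cdots F_{j-1}(t_j)F_j(t)$ for $t\in[t_{j+1},t_j)$, and $\hat F(t)=0$ for $t<t_J$.

Transitions are simulated by Algorithm 1. Its uniform points are supplied by Theorem A, with accuracy $\delta$ and with the ball $B((1-r)e_1,r)$ of Lemma 3.1. The attempt is aborted if a subroutine aborts, fails or exceeds its time bound, or if more than $2000M$ uniform points are requested.

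---

LEMMA 3.2. *Assume that $\gamma(K)\ge p_0$ and $\pi_K(K')\ge1/3$. A descent started from $\pi_K$, with exact transitions, can be coupled with a variable of law $\pi_{K'}$ so that it returns this variable with probability at least $1-6R\delta$.*

PROOF. Let $\mu_0=\pi_K$, and let $\mu_{i+1}$ be the restriction of $\mu_iQ_K^n$ to $K\setminus K'$. Each $\mu_i$ has a density with values in $[0,1]$ with respect to $\pi_K$. By reversibility and Proposition 1.2,

$$\|\mu_iQ_K^n-\mu_i(K)\pi_K\|_1\le\delta.$$

So the descent aborts with probability $\mu_R(K)\le(2/3)^R+3\delta\le4\delta$. The law of its output is the restriction of $\sum_{i<R}\mu_iQ_K^n$ to $K'$. In $L^1$, this measure is within $R\delta$ of a multiple of $\pi_{K'}$, and hence within $2R\delta+4\delta$ of $\pi_{K'}$. □

PROOF OF THEOREM 2.2. We compare an attempt with an *ideal attempt*, in which:

- the uniform points are exact and their number is not limited;
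- an irregular run of Algorithm 1 is completed at no cost by an exact draw from $D\cap\mathbb S$;
- the output of each descent is replaced by the variable of Lemma 3.2.

We stop the ideal attempt after the first stage $j$ at which the following inequality fails:

$$\sup_{t\le t_j}\Big|F_j(t)-\frac{F(t)}{F(t_j)}\Big|\le\frac\varepsilon{8J}.\tag{3.1}$$

As long as (3.1) holds, we have

$$F(t_{j+1})\ge\tfrac13F(t_j),\qquad F(t_{j+1}-)\le\tfrac23F(t_j).\tag{3.2}$$

In particular $F(t_j)\ge3^{-J}\ge p_0$, so Lemmas 3.1 and 3.2 apply to every descent that is performed.

*Accuracy of the ideal attempt.* Given the previous stages, the $N$ points of stage $j$ are independent with law $\pi_{K_{t_j}}$. By the Dvoretzky–Kiefer–Wolfowitz inequality [25], (3.1) fails at that stage with probability at most $2\exp(-2N(\varepsilon/8J)^2)\le\beta'/(2J)$.

Assume that (3.1) holds at all stages. For $t\ge t_J$, the number $\hat F(t)$ is a product of at most $J$ factors, each of which is at least $1/2$. So

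$$\Big(1-\frac\varepsilon{4J}\Big)^J\le\frac{F(t)}{\hat F(t)}\le\Big(1+\frac\varepsilon{4J}\Big)^J,$$

and $|\hat F(t)-F(t)|\le\varepsilon F(t)$.

If $F(t_J-)>0$, then $F$ is continuous at $t_1,\dots,t_J$ by the definition of a score, and (3.2) gives $F(t_J)\le(2/3)^J<e^{-L}$. In every case, then, $F(t)<e^{-L}$ for $t<t_J$. This proves (2.1).

*Comparison with the real attempt.* There are at most $NJ^2$ descents. In the ideal attempt, extend each of them to $Rn$ transitions for the purpose of counting. This gives at most $M$ transitions. Given the previous stages, each of them starts from its stationary law.

Couple the two attempts until the ideal one stops or the limit of $2000M$ uniform points is reached. They can separate only at an irregular transition, at the end of a descent, or at a call to Theorem A. By Lemmas 3.1(ii) and 3.2, this happens with probability at most

$$3M\delta+6NJ^2R\delta+2000M\delta\le2009M\delta.$$

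Since $M\le C(L/\varepsilon\beta')^6\log^2(1/\delta)$, this is at most $\beta'/2$ when $C_0$ is large enough.

Therefore, whatever the value of $\eta$, the attempt returns a function violating (2.1) with probability at most $\beta'=\beta\eta$. Summing over $\eta=2^{-i}$, $i\ge1$, gives a total of at most $\beta$.

*Cost.* By Theorem A, an attempt always uses at most

$$\eta^{-1}\varepsilon^{-2}\Big(L+\log\frac1{\varepsilon\beta\eta}\Big)^C\tag{3.3}$$

evaluations. Suppose that $\eta\le1/\kappa$. By Lemma 3.1(iii), the ideal attempt draws at most $65M$ uniform points on average. By Markov's inequality, the real attempt is then aborted with probability at most $\beta'+65/2000\le1/8$.

Let $i_0=\lceil\log_2\kappa\rceil$. For $i>i_0$, the $i$th attempt is made with probability at most $8^{-(i-i_0)}$. So the algorithm terminates almost surely, and summing (3.3) gives (2.2). Forming a point $y+\sqrt\eta\,\Xi a$ takes $O(dk)$ operations, which gives the last assertion of the theorem. □

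### 3.3. *Examples.*

*Multivariate normal probabilities.* Let $A\in\mathbb R^{m\times d}$ and $b\in\mathbb R^m$, and assume that $\mathbb P(AG\le b)\ge p$. The score $g(x)=\max_i((Ax)_i-b_i)$ has polyhedral level sets. By Theorems 2.2 and 2.4(ii), this probability is computed with relative error $\varepsilon$ and confidence $1-\beta$ from an expected number of at most

$$\varepsilon^{-2}\log^C\!\big(m/(p\varepsilon\beta)\big)$$

products of $A$ by a vector. The running time is thus nearly linear in the size of $A$. No assumption is made on the covariance matrix $AA^*$, which may be singular.

*Barrier options.* Consider a Black–Scholes model with $I$ assets and arbitrary correlations, monitored at $\bar N$ dates. The logarithms of the prices are affine functions of $G$. Take a call or a put on one asset, or a call on the worst asset, which is knocked out by lower and upper barriers on any of the assets.

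Let $\chi$ be the maximum of the affine functions describing the barriers and the strike. The level sets of the score (2.3) are polyhedra with at most $(2\bar N+1)I$ facets. By Corollary 2.3, the price is obtained with relative error $\varepsilon$ from

$$\varepsilon^{-2}\log^C\!\big(I\bar NV/(\varepsilon\beta)\big)\tag{3.4}$$

evaluations, where $V$ is any upper bound on (0.1). This holds however far the option is out of the money and however narrow the corridors are. A best-of call is a sum of $I$ payoffs of the same kind, according to which asset is the best, and is priced term by term.

*Asian basket puts.* Assume that the dates $T_1,\dots,T_{\bar N}$ form a regular grid starting from $0$, and that the driving Brownian motions $W^i$ have a common correlation $\varrho>0$. The payoff is $(-g)^+$, where $g$ is a positive combination of the prices minus the strike. This function is convex, and it is nondecreasing in each of the variables $u_{ij}\cdot G=W^i_{T_j}/\sqrt{T_j}$.

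Let $\bar W$ be the sum of the $W^i$, normalized to be a standard Brownian motion. Its correlation with each $W^i$ is at least $\sqrt\varrho$. Choose the unit vector $e$ so that $e\cdot G$ is a positive multiple of $\sum_ll^{-1/2}(\bar W_{T_l}-\bar W_{T_{l-1}})$, with $T_0=0$. Since $\sum_{l\le j}l^{-1/2}\ge\sqrt j$, we have $u_{ij}\cdot e\ge\sqrt{\varrho/(1+\log\bar N)}$. By Theorem 2.4(iii), the cost is again (3.4), up to a factor depending only on $\varrho$.

**Conclusion.** For convex events and log-concave payoffs of a normal vector, the factor $V$ in the cost of the crude Monte Carlo method can be replaced, automatically, by a power of $\log V$ times a sensitivity to the variance. Up to logarithms, this sensitivity is at most $\sqrt d$ in general, and it is bounded for polyhedra and for monotonic functions of positively correlated assets. Without such structure, no method improves on crude Monte Carlo by more than a constant factor uniformly in the dimension.

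These are complexity results. We have not optimized the exponent $C$ or the constants, which are too large for the algorithm to be run as written, and we report no numerical experiments. Two questions remain open. When $\log(1/p)$ is polylogarithmic in $d$, our bounds place the worst-case cost between $\exp(c\log^{1/3}d)$ and $d^{1/2+o(1)}$, and we do not know its true order. Also, calls on arithmetic baskets are not covered, because their exercise region is the complement of a convex set.
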